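\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention and notation}[theorem]{Convention and Notation}
\newtheorem{notation and reminder}[theorem]{Notation and Reminder}
\newtheorem{notation and remark}[theorem]{Notation and Remark}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{construction and examples}[theorem]{Construction and Examples}
\newtheorem{problem and remark}[theorem]{Problem and Remark}

\newcommand\reg{\operatorname{reg}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbb{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cI{\mathcal{I}}
\newcommand\cM{\mathcal{M}}
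\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cW{\mathcal{W}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cT{\mathcal{T}}
\newcommand\Lot{\otimes^{\mathbf{L}}}

\begin{document}

\title[ON THE REGULARITY OF SMOOTH VARIETIES]
{ON THE REGULARITY OF SMOOTH VARIETIES IN ARBITRARY DIMENSION AND CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X \subset \PP^r$ be a smooth projective variety of dimension $n$ and degree $d$, with hyperplane class $H$, and let $\mu$ be the least real number for which $\mu H-(K_X+nH)$ is nef. We prove that the Castelnuovo-Mumford regularity of $X$ is at most $d+n\mu$, in every characteristic. In characteristic $0$, the factor $n$ may be replaced by the codimension. It follows that $\reg(X) \leq 2d-2$ for all subcanonical complex manifolds, hence for all complex manifolds with $r \leq 2n-2$, and that $\reg(X) < \frac{17}{8}d$ for all complex manifolds of Picard number one. These bounds hold in all degrees and do not depend on the dimension. It also follows that Mumford's bound $\reg(X) \leq (n+1)(d-2)+2$ is valid in positive characteristic. The proof is a form of Newton interpolation, carried out on the Galois closure of a linear projection.
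\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The regularity problem}
Let $X \subset \PP^r$ be a non-degenerate irreducible projective variety of dimension $n$, codimension $c \geq 2$ and degree $d$ over an algebraically closed field $\Bbbk$. Eisenbud and Goto \cite{EG} conjectured that $\reg(X) \leq d-c+1$. This holds for curves \cite{GLP} and for smooth complex surfaces \cite{Pi}, \cite{L1}. Brodmann, Lee, Park and Schenzel \cite{BLPS} proved that equality holds for surfaces of maximal sectional regularity. McCullough and Peeva \cite{MP} showed that the conjecture fails for singular varieties, so that the smooth case is now the central one.

Let $X$ be smooth and let $\mathrm{char}(\Bbbk)=0$. In low dimension, the method of generic projections gives bounds close to the conjectured one (see for example \cite{K}). In arbitrary dimension, Mumford \cite{BM} deduced from Kodaira vanishing that
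\begin{equation}\label{eq:mumford}
\reg(X) \leq (n+1)(d-2)+2.
\end{equation}
Bertram, Ein and Lazarsfeld \cite{BEL} proved that $\reg(X) \leq c(d-1)+1$, and Kwak and Park \cite{KP} proved that $\reg(X) \leq n(d-2)+1$. Each of these three estimates multiplies the degree by about $n$ or $c$. There are also bounds in terms of finer data: the cokernels of certain multiplication maps \cite{KP}, or the whole Hilbert polynomial \cite{R2}.

\subsection*{A bound with an additive error term}
We show that the factor $n$ or $c$ need not be applied to the degree, but only to a numerical measure of the canonical class. Let $H$ be the hyperplane class of the smooth variety $X$ and set
$$\mu(X) := \min\{t \in \mathbb{R} \mid tH-(K_X+nH) \mbox{ is nef}\}.$$

\begin{theorem}\label{thm:main}
Let $X \subset \PP^r$ be a smooth non-degenerate irreducible projective variety of dimension $n \geq 1$, codimension $c \geq 2$ and degree $d$.
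\begin{itemize}
\item[\rm{(a)}] In every characteristic, $\reg(X) \leq d+\lfloor n\,\mu(X)\rfloor$.
\item[\rm{(b)}] If $\mathrm{char}(\Bbbk)=0$, then $\reg(X) \leq d+\lfloor \min\{n,c\}\,\mu(X)\rfloor$.
\end{itemize}
\end{theorem}

If $K_X$ is numerically proportional to $H$, then $\mu(X)$ is at most about $d/c$. So the codimension cancels out, and we get bounds in terms of the degree alone.

\begin{corollary}\label{cor:uniform}
Let $X$ be as in Theorem~\ref{thm:main}, and assume that $\mathrm{char}(\Bbbk)=0$ or that $r \geq 2n$.
\begin{itemize}
\item[\rm{(a)}] If $K_X$ is numerically equivalent to an integer multiple of $H$, then $\reg(X) \leq 2d-2$.
\item[\rm{(b)}] If $X$ has Picard number one, then $\reg(X) \leq \frac{17}{8}d-2$.
\item[\rm{(c)}] If $\mathrm{char}(\Bbbk)=0$ and $r \leq 2n-2$, then $\reg(X) \leq 2d-2$.
\end{itemize}
\end{corollary}

The next corollary needs no hypothesis on the field. We have not found its first statement in the literature for $\mathrm{char}(\Bbbk)>0$, where Kodaira vanishing fails.

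\begin{corollary}\label{cor:anychar}
Let $X$ be as in Theorem~\ref{thm:main}, in any characteristic.
\begin{itemize}
\item[\rm{(a)}] Mumford's bound \eqref{eq:mumford} holds.
\item[\rm{(b)}] If $H-K_X$ is nef, then $\reg(X) \leq d+n(n+1)$.
\end{itemize}
\end{corollary}

Statement (b) applies to all embeddings of Fano, Calabi-Yau and abelian varieties, and to all canonical and pluricanonical embeddings. The embedding linear system is nowhere assumed to be complete.

We do not prove the Eisenbud-Goto conjecture for smooth varieties: the error term of Theorem~\ref{thm:main} remains, and we do not recover the summand $-c+1$. The coefficient $1$ of $d$ in the theorem is optimal in every dimension.

\subsection*{The method}
After a base change, a linear projection $X \to \PP^n$ splits into $d$ sections, each of them cut out by linear equations. As in Newton's interpolation formula, we divide by the ideals of these sections one after the other, and each division costs one degree. The obstruction to a division lies in the cohomology of the exterior powers of the conormal bundle. Its vanishing needs a margin of $n\mu(X)$ degrees, but the same margin serves for all divisions. No information on the singularities of the projection is needed, and this is why the dimension is not restricted.

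Several ingredients go back to earlier work. The model for our product of ideals is the regularity of products and intersections of linear ideals, due to Conca and Herzog \cite{CH} and to Derksen and Sidman \cite{DS}. Exterior powers of the conormal bundle occur as Koszul homology in a similar way in the work of Ein and Lazarsfeld \cite{EL}. Replacing Kodaira vanishing by Frobenius and Serre vanishing is a known device (see for example \cite{Ke}). The passage from $n$ to $c$ uses a special case of Demailly's vanishing theorem \cite{D}.

\subsection*{Preview of results}
\textit{Section 2:} We list the known results to be used and estimate the invariant $\mu(X)$ (see Lemma~\ref{lem:mu}).\\
\textit{Section 3:} We construct a cover of $\PP^n$ which splits the projection, together with a sheaf on it which satisfies Kodaira-type vanishing (see Proposition~\ref{prop:cover}).\\
\textit{Section 4:} We prove a vanishing theorem for the exterior powers of the conormal bundle on this cover (see Proposition~\ref{prop:conormal}).\\
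\textit{Section 5:} We carry out the interpolation and prove Theorem~\ref{thm:main} and its corollaries.\\
\textit{Section 6:} We test the theorem on a family of scrolls and pose two problems.

\section{Preliminaries}

\subsection*{Conventions and known results}

\begin{convention and notation}\label{conv}
(A) Throughout, $X \subset \PP^r$ is as in Theorem~\ref{thm:main}, $\cI_X$ is its sheaf of vanishing ideals and $\mu := \mu(X)$. The inequality $\reg(X) \leq m$ means that $H^s(\PP^r,\cI_X(m-s))=0$ for all $s \geq 1$.

(B) We write $\HH^s$ for hypercohomology. If $\cF^\bullet$ is a bounded complex of coherent sheaves, then $\HH^s(\cF^\bullet)=0$ provided that $H^{s+j}(\cF^{-j})=0$ for all $j$. The same holds with the cohomology sheaves of $\cF^\bullet$ in place of its terms.
\end{convention and notation}

\begin{reminder}\label{rem:known}
(A) (Kawamata-Viehweg and Grauert-Riemenschneider, see \cite[Section 4.3]{L2}) Let $Y$ be a smooth projective variety in characteristic $0$. Then $H^q(Y,\omega_Y \otimes L)=0$ for all $q>0$ and all nef and big line bundles $L$. Moreover $R^q\nu_*\omega_Y=0$ for all $q>0$ and each generically finite morphism $\nu$ from $Y$ onto a projective variety.

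(B) (Fujita \cite{F}) Let $L$ be an ample line bundle and $\cF$ a coherent sheaf on a projective variety $Y$, in any characteristic. Then there is an integer $t_0$ such that $H^q(Y,\cF \otimes L^t \otimes N)=0$ for all $q>0$, all $t \geq t_0$ and all nef line bundles $N$.

(C) (Hochster \cite{H}) A regular ring containing a field is a direct summand of each of its module-finite extension rings.

(D) (Castelnuovo; see \cite{R1} for positive characteristic) Write $d-1=tc+\varepsilon$ with integers $t$ and $0 \leq \varepsilon < c$. The genus $g$ of a smooth non-degenerate irreducible curve of degree $d$ in $\PP^{c+1}$ satisfies $2g \leq t(t-1)c+2t\varepsilon$.

(E) (Barth-Larsen, see \cite[Section 3.2]{L2}) If $\mathrm{char}(\Bbbk)=0$ and $r \leq 2n-2$, then the Picard group of $X$ is generated by $H$.
\end{reminder}

\subsection*{Estimates for the canonical class}
The upper bound in the first of the following statements is Mumford's observation on double point divisors \cite{BM}. We include its proof to show that the characteristic plays no role.

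\begin{lemma}\label{lem:mu}
The invariant $\mu$ has the following properties.
\begin{itemize}
\item[\rm{(a)}] $0<\mu \leq d-2$.
\item[\rm{(b)}] If $K_X$ is numerically a rational multiple of $H$, then $c\mu \leq \frac{9}{8}d-2$.
\item[\rm{(c)}] If $K_X$ is numerically an integer multiple of $H$, then $c\mu \leq d-2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): Let $g$ be the genus of a general linear curve section of $X$. As $d \geq 3$,
\begin{equation}\label{eq:genus}
\mu d \geq (K_X+nH)\cdot H^{n-1}=2g-2+d>0.
\end{equation}
Let $x \in X$. The closed cone over $X$ with vertex $x$ has dimension $n+1$ and contains the embedded tangent space at $x$. So a general $(c-2)$-plane misses it. Projection from such a plane gives a finite morphism $f:X \to X' \subset \PP^{n+1}$ onto a hypersurface, which is an isomorphism over a neighborhood of $f(x)$. In particular $\deg(X')=d$. By duality, the conductor ideal of $f$ in $\cO_X$ is isomorphic to $\omega_X \otimes f^*\omega_{X'}^{-1}$. Hence it defines an effective divisor of class $(d-n-2)H-K_X$ which avoids $x$. This class is therefore nef, so $\mu \leq d-2$.

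(b): In this case, the first inequality of \eqref{eq:genus} is an equality. In the notation of Reminder~\ref{rem:known} (D) we get
$$c\mu d \leq t^2c^2+2tc\varepsilon+c(\varepsilon-1)=d(d-2)+(\varepsilon-1)(c-\varepsilon-1),$$
that is
\begin{equation}\label{eq:cast}
c\mu \leq d-2+\frac{(\varepsilon-1)(c-\varepsilon-1)}{d}.
\end{equation}
If $\varepsilon=0$, this gives $c\mu \leq d-2$. If $\varepsilon \geq 1$, we apply the inequality $8uv \leq (2u+v)^2$ and use that $d \geq c+\varepsilon+1$. We get $8(\varepsilon-1)(c-\varepsilon-1) \leq (c+\varepsilon-3)^2 \leq d^2$, as required.

(c): Now $\mu$ is an integer, and we may assume that $\varepsilon \geq 1$. If $\mu \geq t+1$, then $c\mu \geq d-2+(c-\varepsilon+1)$. This contradicts \eqref{eq:cast}, as $\varepsilon-1<d$. So $c\mu \leq tc=d-1-\varepsilon \leq d-2$.
\end{proof}

\subsection*{The conormal bundle}

\begin{notation and reminder}\label{not:conormal}
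(A) We set
$$V := H^0(\PP^r,\cO_{\PP^r}(1)), \quad \cN := (\cI_X/\cI_X^2)(1), \quad \cR := \omega_X(n+1).$$
By the conormal sequence and the Euler sequence, $\cN$ is a subbundle of rank $c$ of $V \otimes \cO_X$, and $\det(\cN^\vee)=\cR$. By the definition of $\mu$, for all integers $b$ and $l \geq 0$,
\begin{equation}\label{eq:ample}
\cR^{-l}(b) \mbox{ is ample if } b>l(1+\mu).
\end{equation}

(B) As $X$ is locally a complete intersection, we have $\Tor_h^{\cO_{\PP^r}}(\cO_X,\cO_X) \cong \bigwedge^h(\cI_X/\cI_X^2)$. So the non-zero cohomology sheaves of $\cI_X \Lot \cO_X$ are the vector bundles
$$\big(\textstyle\bigwedge^h\cN\big)(-h), \mbox{ in cohomological degree } 1-h \quad (1 \leq h \leq c).$$
\end{notation and reminder}

The next lemma is a form of Cramer's rule.

\begin{lemma}\label{lem:cramer}
There are sections $s_0,\ldots,s_n \in H^0(X,\cR)$ without a common zero such that, for all $j$ and all $1 \leq h \leq c$, the multiplication map
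$$s_j:\textstyle\bigwedge^h\cN \otimes \cR^{-1} \longrightarrow \bigwedge^h\cN$$
factors through $\bigwedge^hV \otimes \cR^{-1}$.
\end{lemma}

\begin{proof}
Each linear form $\varphi$ on $\bigwedge^cV$ restricts to a linear form on $\bigwedge^c\cN$, that is to a section $s_\varphi$ of $\cR$. These sections generate $\cR$, so that $n+1$ general ones have no common zero. Consider the map
$$\textstyle\bigwedge^hV \otimes \cO_X \longrightarrow \big(\bigwedge^{c-h}\cN\big)^\vee \cong \bigwedge^h\cN \otimes \cR, \quad u \mapsto \big(w \mapsto \varphi(u \wedge w)\big).$$
Its restriction to $\bigwedge^h\cN$ is multiplication by $s_\varphi$. It remains to tensor with $\cR^{-1}$.
\end{proof}

\section{Splitting a Linear Projection}

\subsection*{The splitting cover}
We fix a linear space $\Lambda=\PP^{c-1} \subset \PP^r$ which misses $X$ and also misses the embedded tangent space at some point of $X$. Projection from $\Lambda$ induces a morphism
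$$\pi:X \longrightarrow P := \PP^n$$
which is finite of degree $d$ and generically \'etale. It is flat, as $X$ and $P$ are smooth.

\begin{proposition}\label{prop:cover}
There are an integral projective variety $Y$ of dimension $n$, a surjective morphism $\nu:Y \to P$, morphisms $a_1,\ldots,a_d:Y \to X$ with $\pi \circ a_i=\nu$, and a coherent sheaf $\cM$ on $Y$ with the following properties.
\begin{itemize}
\item[\rm{(a)}] The scheme $X \times_P Y$ is reduced, and it is the union of the graphs of $a_1,\ldots,a_d$.
\item[\rm{(b)}] $R^q\nu_*\cM=0$ for all $q>0$, and $\omega_P$ is a direct summand of $\nu_*\cM$.
\item[\rm{(c)}] $H^q\big(Y,\cM \otimes a_i^*(\cR^{-l}(b))\big)=0$ for all $i$, whenever $q>0$, $0 \leq l \leq n$ and $b>l(1+\mu)$.
\item[\rm{(d)}] If $\mathrm{char}(\Bbbk)=0$, then $Y$ is smooth and $\cM=\omega_Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Y_0$ be the normalization of $P$ in a Galois closure of the separable field extension $\Bbbk(X)/\Bbbk(P)$. The $d$ embeddings of $\Bbbk(X)$ in this closure define finite $P$-morphisms $Y_0 \to X$. In characteristic $0$, let $Y$ be a projective resolution of singularities of $Y_0$. Otherwise let $Y := Y_0$. Let $\nu$ and $a_1,\ldots,a_d$ be the induced morphisms.

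The scheme $X \times_P Y$ is flat over the integral scheme $Y$. So all its associated points lie in the generic fiber, which consists of the $d$ reduced points given by the $a_i$. This proves (a).

In characteristic $0$ we set $\cM := \omega_Y$. Pulling back $n$-forms gives a map $\omega_P \to \nu_*\omega_Y$, which is split by the trace divided by $\deg(\nu)$. The other claims follow from Reminder~\ref{rem:known} (A) and \eqref{eq:ample}.

Now let $\mathrm{char}(\Bbbk)=p>0$, so that $\nu$ and the $a_i$ are finite. Let $\omega_Y$ be the dualizing sheaf of $Y$, so that $\nu_*\omega_Y=\mathcal{H}om(\nu_*\cO_Y,\omega_P)$. By Reminder~\ref{rem:known} (C), the inclusion
$$\bigoplus_{j \geq 0}H^0(P,\cO_P(j)) \subset \bigoplus_{j \geq 0}H^0(Y,\nu^*\cO_P(j))$$
splits, and the degree zero component of a splitting is again a splitting. So $\cO_P$ is a direct summand of $\nu_*\cO_Y$, and $\omega_P$ is a direct summand of $\nu_*\omega_Y$. Let $F$ denote the absolute Frobenius morphism. For each $e \geq 1$, the map $\cO_P \to F^e_*\cO_P$ splits, so that by duality $\omega_P$ is a direct summand of $F^e_*\omega_P$. We set
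$$\cM := F^e_*\omega_Y.$$
As $\nu_*\cM=F^e_*\nu_*\omega_Y$, statement (b) holds for all $e$. Moreover,
$$H^q(Y,\cM \otimes L)=H^q(Y,\omega_Y \otimes L^{p^e})$$
for each line bundle $L$ on $Y$. For fixed $i$ and $l$, the line bundle in (c) is ample for the least admissible $b$, and the other admissible values of $b$ change it by a nef factor. There are finitely many pairs $(i,l)$. So (c) holds for $e \gg 0$ by Reminder~\ref{rem:known} (B).
\end{proof}

From now on we fix these data. Note that $a_i^*\cO_X(1)=\nu^*\cO_P(1)$ for all $i$. We write $\cM(b) := \cM \otimes \nu^*\cO_P(b)$.

\subsection*{The ambient space after base change}

\begin{notation and remark}\label{not:ambient}
(A) Let $Z \to \PP^r$ be the blow-up along $\Lambda$. Then $Z$ is the $\PP^c$-bundle $\mathrm{Proj}(\Sym\cE)$ over $P$, where $\cE=\cO_P(1) \oplus \cO_P^{c}$, and its tautological line bundle is the pull-back of $\cO_{\PP^r}(1)$. As $X$ misses $\Lambda$, we may view $X$ as a subvariety of $Z$. We set
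$$\widetilde{Z} := Z \times_P Y, \quad \mbox{with projections } \psi:\widetilde{Z} \to Z \mbox{ and } \rho:\widetilde{Z} \to Y.$$
Twists of sheaves on $Z$ and on $\widetilde{Z}$ always refer to the pull-back of $\cO_{\PP^r}(1)$. Let $\cI \subset \cO_{\widetilde{Z}}$ be the ideal of $X \times_P Y$, and let
$$\cW := \rho^*\big(\cM(n+1)\big).$$

(B) Let $A_i \subset \widetilde{Z}$ be the graph of $a_i$, and let $\cI_i \subset \cO_{\widetilde{Z}}$ be its ideal. By Proposition~\ref{prop:cover} (a),
\begin{equation}\label{eq:product}
\cI_1\cI_2\cdots\cI_d \subset \cI=\cI_1 \cap \cdots \cap \cI_d.
\end{equation}
The section $A_i$ of $\rho$ corresponds to a surjection $\nu^*\cE \to a_i^*\cO_X(1)$. As $X$ misses $\Lambda$, this map is an isomorphism on the summand $\nu^*\cO_P(1)$. So its kernel is isomorphic to $\cO_Y^c$, and $A_i$ is the zero scheme of a regular section of $\cO_{\widetilde{Z}}(1)^c$. The Koszul complex thus gives a locally free resolution $\mathcal{K}_i$ of $\cI_i$ with
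$$\mathcal{K}_i^{-j}=\cO_{\widetilde{Z}}(-1-j)^{\binom{c}{j+1}} \quad (j \geq 0).$$
\end{notation and remark}

\begin{lemma}\label{lem:ambient}
In the above notation, the following statements hold.
\begin{itemize}
\item[\rm{(a)}] For all $s$ and $k$, the group $H^s(\PP^r,\cI_X(k))$ is a direct summand of $\HH^s(\widetilde{Z},\cI \Lot \cW(k))$.
\item[\rm{(b)}] $H^q(\widetilde{Z},\cW(t))=0$ whenever $q \geq 1$ and $q+t \geq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): Let $\cI' \subset \cO_Z$ be the ideal of $X$. The blow-up is an isomorphism near $X$, so that $\cI'$ is the derived pull-back of $\cI_X$, and $H^s(\PP^r,\cI_X(k))=H^s(Z,\cI'(k))$. As $X$ and $Z$ are flat over $P$, we have $\mathbf{L}\psi^*\cI'=\cI$. The projection formula gives
$$\HH^s(\widetilde{Z},\cI \Lot \cW(k))=\HH^s(Z,\cI'(k) \Lot \mathbf{R}\psi_*\cW).$$
By flat base change, $\mathbf{R}\psi_*\cW$ is the pull-back to $Z$ of $\mathbf{R}\nu_*\cM \otimes \omega_P^{-1}$. By Proposition~\ref{prop:cover} (b), it has $\cO_Z$ as a direct summand.

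(b): Proposition~\ref{prop:cover} (c) with $l=0$ says that $\cM(b)$ has no higher cohomology if $b \geq 1$. We push forward along the $\PP^c$-bundle $\rho$. If $t \geq 0$, then $\mathbf{R}\rho_*\cW(t)=\cM(n+1) \otimes \nu^*\Sym^t\cE$ is a direct sum of sheaves $\cM(b)$ with $b \geq n+1$. If $-c \leq t \leq -1$, then $\mathbf{R}\rho_*\cW(t)=0$. If $t \leq -c-1$, then
$$\mathbf{R}\rho_*\cW(t)=\cM(n+1) \otimes \nu^*\big(\Sym^{-t-c-1}\cE \otimes \det\cE\big)^\vee[-c].$$
In this last case $H^q(\widetilde{Z},\cW(t))$ is a direct sum of groups
$$H^{q-c}(Y,\cM(n+1-u)) \quad \mbox{with } 1 \leq u \leq -t-c \leq q-c.$$
If $q-c>n$, they vanish for reasons of dimension. Otherwise they vanish because $q-c \geq 1$ and $n+1-u \geq 1$.
\end{proof}

\section{A Vanishing Theorem for the Conormal Bundle}

\subsection*{The statement}
In order to treat both parts of Theorem~\ref{thm:main} at once, we set
$$\delta := \begin{cases} \min\{n,c\} & \mbox{ if } \mathrm{char}(\Bbbk)=0,\\ n & \mbox{ if } \mathrm{char}(\Bbbk)>0. \end{cases}$$

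\begin{proposition}\label{prop:conormal}
Let $1 \leq i \leq d$ and $1 \leq h \leq c$. Let $q \geq 1$ and $b$ be integers with $b+q>n+1+\delta\mu$. Then
$$H^q\big(Y,\cM(b) \otimes a_i^*\textstyle\bigwedge^h\cN\big)=0.$$
\end{proposition}

\subsection*{Proof of Proposition~\ref{prop:conormal}}
We may assume that $q \leq n$, and we set $l := n+1-q$. Then $1 \leq l \leq n$ and $b>l+\delta\mu$. We omit the symbol $a_i^*$ and write $\cF := \cM(b) \otimes \bigwedge^h\cN$.

\textit{Case 1: $l \leq \delta$.} In this case $b>l(1+\mu)$. We claim that
\begin{equation}\label{eq:line}
H^{q+u}\big(Y,\cM(b) \otimes \cR^{-1-u}\big)=0 \quad \mbox{for all } u \geq 0.
\end{equation}
This is clear if $q+u>n$. Otherwise $1+u \leq l$, and Proposition~\ref{prop:cover} (c) applies.

Let $s_0,\ldots,s_n$ be as in Lemma~\ref{lem:cramer}. For $0 \leq j \leq n+1$, let $\cT_j$ be the Koszul complex of $s_0,\ldots,s_{j-1}$ on $Y$. Its term in degree $-u$ is a direct sum of copies of $\cR^{-u}$. We have $\cT_0=\cO_Y$, and $\cT_{n+1}$ is a bounded exact complex of vector bundles. For $0 \leq j \leq n$ there is an exact triangle
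$$\cF \otimes \cR^{-1} \otimes \cT_j \stackrel{s_j}{\longrightarrow} \cF \otimes \cT_j \longrightarrow \cF \otimes \cT_{j+1} \stackrel{+1}{\longrightarrow}.$$
By Lemma~\ref{lem:cramer}, its first map factors through the complex
$$\textstyle\bigwedge^hV \otimes \cM(b) \otimes \cR^{-1} \otimes \cT_j,$$
whose $q$-th hypercohomology vanishes by \eqref{eq:line}. Therefore the second map is injective on $\HH^q$. Composing these injections, we obtain
$$H^q(Y,\cF) \hookrightarrow \HH^q(Y,\cF \otimes \cT_{n+1})=0.$$

\textit{Case 2: $l>\delta$.} As $l \leq n$, we must have $\mathrm{char}(\Bbbk)=0$ and $\delta=c$. So $Y$ is smooth, $\cM=\omega_Y$ and $b>c(1+\mu)$. We follow the argument of \cite{D}. With $w := c-h$ we have
$$\cF=\omega_Y \otimes \textstyle\bigwedge^w\cN^\vee \otimes \cR^{-1}(b).$$
If $w=0$, we conclude by Proposition~\ref{prop:cover} (c). Otherwise, let $\gamma:G \to Y$ be the Grassmann bundle of quotients of rank $w$ of $\cN^\vee$, and let $\mathcal{D}$ be the determinant of the universal quotient. Then $\mathbf{R}\gamma_*\mathcal{D}=\bigwedge^w\cN^\vee$ and $\omega_{G/Y}=\mathcal{D}^{-c} \otimes \gamma^*\cR^w$. Hence
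$$H^q(Y,\cF)=H^q(G,\omega_G \otimes L), \quad \mbox{where } L := \mathcal{D}^{c+1} \otimes \gamma^*\big(\cR^{-w-1}(b)\big).$$
Let $G_X$ be the corresponding Grassmann bundle over $X$. As $\cN^\vee$ is a quotient of $V^\vee \otimes \cO_X$, the variety $G_X$ embeds in the product of $X$ with a Grassmannian, and $\mathcal{D}$ comes from the Pl\"ucker line bundle. As $w+1 \leq c$, the line bundle $\cR^{-w-1}(b)$ is ample on $X$ by \eqref{eq:ample}. So $L$ is the pull-back of an ample line bundle under the generically finite morphism $G \to G_X$. It is thus nef and big, and we conclude by Reminder~\ref{rem:known} (A). \qed

\section{Interpolation and the Regularity Bounds}

\subsection*{The product complexes}
In the notation of Notation and Remark~\ref{not:ambient} (B), we set
$$\cC_0 := \cO_{\widetilde{Z}}, \qquad \cC_i := \mathcal{K}_1 \otimes \cdots \otimes \mathcal{K}_i \simeq \cI_1 \Lot \cdots \Lot \cI_i \quad (1 \leq i \leq d).$$
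These complexes play the role of the products $(z-z_1)\cdots(z-z_i)$ in Newton's formula. They are bounded and concentrated in degrees $\leq 0$, and
\begin{equation}\label{eq:terms}
\cC_i^{-j} \mbox{ is a direct sum of copies of } \cO_{\widetilde{Z}}(-i-j).
\end{equation}
They may fail to be exact in negative degrees where the sections $A_i$ meet, but we shall not need any information on this. The inclusions $\cI_i \subset \cO_{\widetilde{Z}}$ give exact triangles
\begin{equation}\label{eq:triangle}
\cC_i \longrightarrow \cC_{i-1} \longrightarrow \cC_{i-1} \otimes \cO_{A_i} \stackrel{+1}{\longrightarrow}.
\end{equation}

\begin{lemma}\label{lem:factor}
In the derived category of $\widetilde{Z}$, the map $\cC_{d-1} \otimes \cI \to \cC_0 \otimes \cI=\cI$ induced by \eqref{eq:triangle} factors through $\cC_d$.
\end{lemma}

\begin{proof}
As $\cI \subset \cI_d$, there is a map $\cC_{d-1} \otimes \cI \to \cC_{d-1} \otimes \cI_d \simeq \cC_d$. By \eqref{eq:product}, multiplication defines a map
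$$\cC_d \longrightarrow \mathcal{H}^0(\cC_d)=\cI_1 \otimes \cdots \otimes \cI_d \longrightarrow \cI.$$
A morphism from a complex concentrated in degrees $\leq 0$ to a sheaf is determined by its effect on $\mathcal{H}^0$. On $\mathcal{H}^0$, both the composite of these two maps and the map in question are the multiplication $\cI_1 \otimes \cdots \otimes \cI_{d-1} \otimes \cI \to \cI$. So they agree.
\end{proof}

\begin{lemma}\label{lem:steps}
Let $s \geq 1$ and $k$ be integers with $s+k \geq d+\lfloor\delta\mu\rfloor$. Then
\begin{itemize}
\item[\rm{(a)}] $\HH^s(\widetilde{Z},\cC_d \otimes \cW(k))=0$.
\item[\rm{(b)}] For $1 \leq i \leq d-1$, the natural map
$$\HH^s\big(\widetilde{Z},\cC_i \otimes \cI \Lot \cW(k)\big) \longrightarrow \HH^s\big(\widetilde{Z},\cC_{i-1} \otimes \cI \Lot \cW(k)\big)$$
is surjective.
\end{itemize}
\end{lemma}

\begin{proof}
(a): By \eqref{eq:terms}, it suffices to show that $H^{s+j}(\widetilde{Z},\cW(k-d-j))=0$ for all $j \geq 0$. As $s+k \geq d$, this follows from Lemma~\ref{lem:ambient} (b).

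(b): By \eqref{eq:triangle}, it suffices to show that $\HH^s$ vanishes on the derived restriction of $\cC_{i-1} \otimes \cI \Lot \cW(k)$ to $A_i \cong Y$. We look at the three factors separately.
\begin{itemize}
\item[(1)] By \eqref{eq:terms}, the restriction of $\cC_{i-1}$ has a direct sum of copies of $\nu^*\cO_P(1-i-j)$ in degree $-j$, for $j \geq 0$.
\item[(2)] By the proof of Lemma~\ref{lem:ambient} (a), $\cI$ is the derived pull-back of $\cI_X$. So its derived restriction is $\mathbf{L}a_i^*(\cI_X \Lot \cO_X)$. By Notation and Reminder~\ref{not:conormal} (B), this complex has the locally free cohomology sheaves $a_i^*\bigwedge^h\cN \otimes \nu^*\cO_P(-h)$ in degree $1-h$, for $1 \leq h \leq c$.
\item[(3)] As $\rho$ is flat and $A_i$ is a section of $\rho$, the derived restriction of $\cW(k)$ is $\cM(n+1+k)$.
\end{itemize}
According to Convention and Notation~\ref{conv} (B), it remains to show that
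$$H^q\big(Y,\cM(b) \otimes a_i^*\textstyle\bigwedge^h\cN\big)=0 \quad \mbox{for } q=s+j+h-1 \mbox{ and } b=n+2+k-i-j-h.$$
Here $q \geq 1$. As $i \leq d-1$, we also have
$$b+q=n+1+s+k-i \geq n+2+\lfloor\delta\mu\rfloor>n+1+\delta\mu.$$
So Proposition~\ref{prop:conormal} applies.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
Let $s \geq 1$ and $k := d+\lfloor\delta\mu\rfloor-s$. By Lemma~\ref{lem:steps} (b), the map
$$\HH^s\big(\widetilde{Z},\cC_{d-1} \otimes \cI \Lot \cW(k)\big) \longrightarrow \HH^s\big(\widetilde{Z},\cI \Lot \cW(k)\big)$$
is surjective. By Lemma~\ref{lem:factor}, it factors through $\HH^s(\widetilde{Z},\cC_d \otimes \cW(k))$, which vanishes by Lemma~\ref{lem:steps} (a). So its target is zero, and Lemma~\ref{lem:ambient} (a) yields $H^s(\PP^r,\cI_X(k))=0$. Therefore $\reg(X) \leq d+\lfloor\delta\mu\rfloor$. As $\mu>0$ and $\delta \leq n$, both statements follow. \qed

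\subsection*{Proof of Corollary~\ref{cor:uniform}}
If $\mathrm{char}(\Bbbk)=0$ or $r \geq 2n$, then $\delta \leq c$, so that $\reg(X) \leq d+c\mu$. Statements (a) and (b) now follow from Lemma~\ref{lem:mu} (c) and (b) respectively. Statement (c) follows from (a) by Reminder~\ref{rem:known} (E). \qed

\subsection*{Proof of Corollary~\ref{cor:anychar}}
(a): By Theorem~\ref{thm:main} (a) and Lemma~\ref{lem:mu} (a),
$$\reg(X) \leq d+n(d-2)=(n+1)(d-2)+2.$$
(b): If $H-K_X$ is nef, then $\mu \leq n+1$, and we apply Theorem~\ref{thm:main} (a). \qed

\section{Examples and Problems}

\subsection*{Divisors on Segre varieties}
The following scrolls show both the sharpness and the limits of Theorem~\ref{thm:main}. For $n=2$ and $d>5$, they are surfaces of type I in the sense of \cite{BLPS}.

\begin{construction and examples}\label{ex:scrolls}
(A) Let $1 \leq b_1 \leq \cdots \leq b_n$ be integers with sum $d \geq n+2$, and let $\mathcal{B} := \bigoplus_j\cO_{\PP^1}(b_j)$. A general map $\cO_{\PP^1}(1)^{n+1} \to \mathcal{B}$ is surjective, with kernel $\cO_{\PP^1}(n+1-d)$. It embeds $X := \PP(\mathcal{B})$ as a divisor of bidegree $(d-n,1)$ in the Segre variety $\PP^1 \times \PP^n \subset \PP^{2n+1}$. The variety $X$ is smooth and non-degenerate of degree $d$ and codimension $c=n+1$. A general line $\PP^1 \times \{x\}$ meets $X$ in a scheme of length $d-n$, whence
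$$\reg(X) \geq d-n=d-c+1.$$
The class $K_X+nH$ is $d-2$ times the class of a ruling, so that $\mu(X)=(d-2)/b_1$.

(B) If $b_1=\cdots=b_n$, then $\mu(X)<n$ and we get
$$d-n \leq \reg(X) \leq d+n^2-1.$$
Here $d$ may be any large multiple of $n$. So, in every dimension and characteristic, the summand $d$ in Theorem~\ref{thm:main} cannot be replaced by $\theta d$ with $\theta<1$.

(C) If $b_1=1$, then $\mu(X)=d-2$. In this case Theorem~\ref{thm:main} gives no more than \eqref{eq:mumford}.
\end{construction and examples}

\subsection*{Open problems}

\begin{problem and remark}
(A) Lemma~\ref{lem:steps} (a) only needs that $s+k \geq d$. Under this weaker hypothesis, the proof of Lemma~\ref{lem:steps} (b) still applies to all $i<d-\delta\mu$. So the error term is caused by the last $\lfloor\delta\mu\rfloor$ divisions alone. This leads to the question
\begin{itemize}
\item[\rm{(P)}] \textit{Can these last divisions be arranged so as to give $\reg(X) \leq d$ for every smooth variety?}
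\end{itemize}
(B) Apart from the Barth-Larsen theorem, the only step for which we have no substitute in positive characteristic is Case 2 in the proof of Proposition~\ref{prop:conormal}. So we ask
\begin{itemize}
\item[\rm{(Q)}] \textit{Does Theorem~\ref{thm:main} {\rm (b)} hold in every characteristic?}
\end{itemize}
\end{problem and remark}

\end{document}
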